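\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\tf}{\textsc{f}}
\newcommand{\tg}{\textsc{g}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\gep}{\varepsilon}

\begin{document}

\title[Griffiths singularities in pinning models]{Analyticity, Griffiths singularities and optimal Gevrey regularity for a class of generalized pinning models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Giacomin and Havret proved that disorder destroys the big-jump transition of generalized pinning models, and that the free energy is $C^\infty$ in the localized phase. This leaves room for transitions of infinite order. The best known regularity, for the standard pinning model, is Gevrey-3.

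We show that analyticity depends on the law of the disorder. For Gaussian disorder the free energy is real analytic in the whole localized phase. For binary disorder, and for all weights outside a set of zero capacity, it is nowhere analytic on an interval that we identify, and analytic above it.

We also show that the free energy is always Gevrey-2. The index $2$ is optimal when the renewal exponent $\alpha$ is at least one, hence whenever the model without disorder has a big-jump transition.
\end{abstract}

\maketitle

\section{Introduction of the model and results}

\subsection{Disorder, smoothness and Griffiths singularities}

A pinning model is a renewal process whose points collect rewards or penalties. It has a delocalized and a localized phase \cite{G}. Giacomin and Havret \cite{GH} studied a generalization, which includes models of circular DNA, in which the energy is nonlinear in the contact fraction. Without disorder there may be a second transition inside the localized phase, where a macroscopic loop (the \emph{big jump}) appears. The main theorem of \cite{GH} says that with disorder this loop is absent and the free energy is $C^\infty$ in the localized phase. As its authors note, it does not exclude a transition of infinite order.

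Such transitions, caused by large atypical regions of the environment, are known as Griffiths singularities \cite{Gr}. Two lines of work bear on them for the standard pinning model.

\begin{enumerate}
\item \emph{Regularity.} Giacomin and Toninelli \cite{GT} proved that the free energy is $C^\infty$ in the localized phase, and Giacomin and Zamparo \cite{GZ1} that it is Gevrey-3. The same class is obtained for correlated Gaussian disorder in \cite{GLZ}. The estimates of \cite{GZ1} are used in \cite{GZ2} to bound the largest loop by a multiple of the logarithm of the size, also for generalized models.
\item \emph{Singularities.} Kafri and Mukamel \cite{KM} predicted a Griffiths singularity for binary disorder. Their argument uses a reduced model in which one of the two charges is infinite, so that the system splits into homogeneous pieces. For that model, with $\alpha=1/2$, the singularity was established by Giacomin and Greenblatt \cite{GG}.
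\end{enumerate}

For the true model, both the existence of Griffiths singularities and the optimal Gevrey class are stated as open problems in \cite[Sec.~1]{GZ1}. These are the questions we address.

\subsection{The generalized pinning model}

Let $\tau=(\tau_j)_{j\ge0}$ be a renewal process with $\tau_0=0$ and law $\bP$. Its inter-arrival law $K(\cdot)$ satisfies $\sum_{n\ge1}K(n)=1$, $K(n)>0$ for every $n\ge 1$, and $K(n)\sim C_Kn^{-1-\alpha}$ with $\alpha>0$. Hence, for some $c_0\in(0,1]$,
\begin{equation}\label{eq:K}
K(n)\ge c_0n^{-1-\alpha},\qquad \frac{K(m)K(n)}{K(m+n)}\ge c_0\min(m,n)^{-1-\alpha}.
\end{equation}
As in \cite[Def.~1.1]{GH}, let $\Psi(m,N)=Q(m,N)\exp(NH(m/N))$. The function $H$ is concave, real analytic on $(0,1)$ and continuous up to the boundary, where the value $-\infty$ is allowed. The factor $Q\geq 0$ is at most $e^{o(N)}$ uniformly in $m$, and at least $e^{-o(N)}$ uniformly for $m/N$ in compact subsets of $(0,1)$.

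Let $\cM$ be the set of probability measures on $\bbR$ with all exponential moments finite. For IID charges $(x_j)$ with law $\nu\in\cM$, the free energy is the almost sure and $\mathbb L^1$ limit
\[
\tf_H(\nu,h):=\lim_{N\to\infty}\frac1N\log\bE\Big[e^{\sum_{j=1}^N(x_j+h)\ind_{j\in\tau}}\,\Psi\big(|\tau\cap(0,N]|,N\big)\ind_{N\in\tau}\Big].
\]
In \cite{GH} one has $x_j=\beta\omega_j$ with $\omega_j$ standardized. Up to a shift of $h$, the case $\beta>0$ is therefore the case in which $\nu$ is \emph{non degenerate}, that is, not a Dirac mass.

For the standard model $\Psi\equiv1$ we write $\tf(\nu,h)$ and $h_c(\nu):=\inf\{h:\tf(\nu,h)>0\}$. The localized phase of the generalized model is $h>h_c^H(\nu):=h_c(\nu)-H'(0)\in[-\infty,\infty)$, see \cite[Th.~1.7]{GH}.

\subsection{Results}

A smooth function $u$ on an open interval is \emph{Gevrey-$s$}, $s\ge1$, if on every compact subinterval $|u^{(r)}|\le C^{r+1}(r!)^s$ for some $C$ and all $r$. Gevrey-1 means real analytic. If $\nu$ is non degenerate and $a:=\inf\operatorname{supp}\nu>-\infty$, then $-a>h_c(\nu)$ (see Section~\ref{sec:2}), and we set
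\[
h_G^H(\nu):=-a-H'\big(\partial_h\tf(\nu,-a)\big)>h_c^H(\nu).
\]
For the standard model this is $-a$, the critical point of the most repulsive homogeneous environment.

\begin{theorem}\label{th:reg}
Let $\nu\in\cM$ be non degenerate.
\begin{enumerate}
\item $\tf_H(\nu,\cdot)$ is Gevrey-$2$ on $(h_c^H(\nu),\infty)$.
\item If $|\int e^{itx}\nu(\mathrm dx)|\le C\exp(-c|t|^\theta)$ for some $C,c>0$, $\theta\in(0,1]$ and all $t\in\bbR$, then $\tf_H(\nu,\cdot)$ is Gevrey-$(2-\theta)$ on $(h_c^H(\nu),\infty)$. In particular, for Gaussian disorder it is real analytic in the whole localized phase.
\item If $\inf\operatorname{supp}\nu>-\infty$, then $\tf_H(\nu,\cdot)$ is real analytic on $(h_G^H(\nu),\infty)$.
\end{enumerate}
\end{theorem}

For discrete disorder, part (3) is typically sharp. Recall that a \emph{polar} set is a set of zero logarithmic capacity. It has Hausdorff dimension zero, hence Lebesgue measure zero.

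\begin{theorem}\label{th:griffiths}
Let $b\in\bbR$, let $\nu_1$ be a probability with finite support in $(-\infty,b)$, and set $\nu_p:=(1-p)\delta_b+p\nu_1$. There is a polar set $\mathcal E\subset(0,1)$, independent of $\Psi$, such that for every $p\in(0,1)\setminus\mathcal E$ the set of points of the localized phase at which $\tf_H(\nu_p,\cdot)$ is not analytic is exactly
\[
\big(h_c^H(\nu_p),\,h_G^H(\nu_p)\big].
\]
\end{theorem}

The last result concerns part (1). We give $\cM$ the topology of the norms $\|\sigma\|_k:=\int e^{k|x|}|\sigma|(\mathrm dx)$, $k=0,1,\ldots$, which is completely metrizable. We write $\|\cdot\|$ for the total variation norm $\|\cdot\|_0$.

\begin{theorem}\label{th:optimal}
For every $\nu$ in a residual (hence dense) subset of $\cM$, every $\Psi$ and every $s<1+\min(\alpha,1)$, the function $\tf_H(\nu,\cdot)$ is not Gevrey-$s$ on any open subinterval of $(h_c^H(\nu),\infty)$. In particular, for $\alpha\ge1$ the index $2$ in Theorem~\ref{th:reg}(1) cannot be lowered.
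\end{theorem}

We add three comments.
\begin{enumerate}
\item All the statements include the standard model, and none requires the disorder to be weak or strong.
\item For Gaussian disorder the big-jump transition leaves no singularity at all. For binary disorder the singularity predicted in \cite{KM} is the endpoint of a whole interval of singularities.
\item The big-jump transition of the model without disorder occurs only for $\alpha>1$. In that whole range Theorems~\ref{th:reg} and~\ref{th:optimal} identify the best Gevrey class valid for all disorder laws.
\end{enumerate}

\begin{rem}\rm
The following is not proved here. We do not know whether $\mathcal E$ can be taken empty, so Theorem~\ref{th:griffiths} does not decide a prescribed weight such as $p=1/2$. For $\alpha<1$ we only place the optimal index in $[1+\alpha,2]$. We do not claim that the index $2-\theta$ is optimal for $\theta\in(0,1)$.
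\end{rem}

\subsubsection*{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:2} reduces the three theorems to $\Psi\equiv1$ and presents the main tool: the contact density is a holomorphic function of the law of the disorder.
\item Sections~\ref{sec:3}, \ref{sec:4} and~\ref{sec:5} contain the proofs of Theorems~\ref{th:reg}, \ref{th:griffiths} and~\ref{th:optimal}.
\item Section~\ref{sec:6} contains the two-replica estimates behind the main tool.
\end{itemize}

\section{The Legendre transform and a series for the contact density}\label{sec:2}

We use the following known facts. Let $\tf_0(h):=\tf(\delta_0,h)$.
\begin{itemize}
\item[(P1)] $\tf_0(h)=0$ for $h\le0$. For $h>0$, $\tf_0(h)>0$ solves $\sum_nK(n)e^{h-n\tf_0(h)}=1$, and $\tf_0(h)\le Ch^{1/\min(\alpha,1)}$ \cite[Ch.~2]{G}.
\item[(P2)] The logarithm of the partition function is increasing, convex and $1$-Lipschitz in each charge. Hence $\tf(\nu,h)$ is increasing in $\nu$ for the stochastic order, $|\tf(\nu,h)-\tf(\nu',h)|\le\mathbb E|x-x'|$ for any coupling of $\nu$ and $\nu'$, and $h_c(\nu)\le-\int x\,\nu(\mathrm dx)$ by Jensen's inequality.
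\item[(P3)] For non degenerate $\nu$, the map $\partial_h\tf(\nu,\cdot)$ is a $C^\infty$ bijection from $(h_c(\nu),\infty)$ to $(0,1)$ with positive derivative. Moreover $\tf_H(\nu,h)=\sup_{\rho\in[0,1]}(h\rho+H(\rho)+\tg(\rho))$, where $\tg(\rho)=\inf_u(\tf(\nu,u)-\rho u)$ \cite[Th.~1.2, Prop.~2.2, Th.~B.1]{GH}.
\end{itemize}

\subsection{Reduction to the standard model}

\begin{lemma}\label{lem:legendre}
For non degenerate $\nu$, the map $\varphi(u):=u-H'(\partial_h\tf(\nu,u))$ is an increasing diffeomorphism from $(h_c(\nu),\infty)$ to $(h_c^H(\nu),\infty)$. For $s\ge1$, $\tf_H(\nu,\cdot)$ is Gevrey-$s$ near $\varphi(u)$ if and only if $\tf(\nu,\cdot)$ is Gevrey-$s$ near $u$.
\end{lemma}

\begin{proof}
The first claim follows from (P3) and $\varphi'\ge1$. Since $\tg'(\partial_h\tf(\nu,u))=-u$, the maximizer in (P3) for $h=\varphi(u)$ is $\rho=\partial_h\tf(\nu,u)$. Therefore
\[
\partial_h\tf_H(\nu,\varphi(u))=\partial_h\tf(\nu,u),\qquad \varphi^{-1}(h)=h+H'(\partial_h\tf_H(\nu,h)).
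\]
Gevrey classes are stable under differentiation, integration, composition and inversion of diffeomorphisms \cite{Ko}. Both implications follow.
\end{proof}

From now on $\Psi\equiv1$.

\subsection{The contact density as a function of the disorder law}

A \emph{path} from $i$ to $j>i$ is a set $\{i=t_0<\dots<t_k=j\}$. Given complex charges $x$, its weight is $\prod_{l=1}^kK(t_l-t_{l-1})\prod_{l=1}^{k-1}e^{x_{t_l}}$. Let $Z_{i,j}(x)$ be the sum of these weights, and let $x+h$ stand for $(x_j+h)_j$. Then $\tf(\nu,h)=\lim_nn^{-1}\log Z_{0,n}(x+h)$. Set $m_{i,j}(x):=\partial_h\log Z_{i,j}(x+h)|_{h=0}$ and
\[
D_2:=m_{0,2},\qquad D_n:=m_{0,n}-m_{1,n}-m_{0,n-1}+m_{1,n-1}\quad(n\ge3).
\]
The function $D_n$ depends only on $x_1,\dots,x_{n-1}$.

For $n\geq3$, say that two paths \emph{meet} if they share a point of $\{2,\dots,n-2\}$. Let $U_n$ and $V_n$ be the contributions of the pairs that do not meet to $Z_{0,n}Z_{1,n-1}$ and to $Z_{0,n-1}Z_{1,n}$, respectively. Exchanging the two paths after their first meeting point (the Karlin--McGregor argument) is a weight preserving bijection between the remaining pairs. Hence
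\begin{equation}\label{eq:switch}
Z_{0,n}Z_{1,n-1}-U_n=Z_{0,n-1}Z_{1,n}-V_n.
\end{equation}
For real $x$ we set $q_2:=1$ and, for $n\ge3$,
\[
q_n:=\frac{U_n}{Z_{0,n}Z_{1,n-1}}+\frac{V_n}{Z_{0,n-1}Z_{1,n}}\le 2.
\]

\begin{proposition}\label{prop:key}
\
\begin{enumerate}
\item For real $x$, the map $z\mapsto D_n(x+z)$ is holomorphic on $\{z\in\bbC^{n-1}:\sum_j|z_j|\le1/8\}$, where it is bounded by $Cnq_n(x)$. The constant $C$ is universal.
\item Let $\nu_*\in\cM$ and $\tf(\nu_*,h_*)>0$. There are $\gep,c,C>0$ such that
\[
\int q_n(x+h)\,\mu^{\otimes(n-1)}(\mathrm dx)\le Ce^{-cn}
\]
for all $n$, all $h\ge h_*$, and every positive measure $\mu$ within total variation distance $\gep$ of a probability that stochastically dominates $\nu_*$.
\item For $a>0$ there are $c,C>0$ such that $q_n(x)\le Ce^{-cn}$ whenever $x_j\ge a$ for all $j$.
\end{enumerate}
\end{proposition}

Controlling correlations through the meeting of two replicas is an idea of \cite{GT}, developed in \cite{GZ1}. What we need in addition is the stability of the estimate under perturbations of the disorder law.

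In the setting of part (2), let $\sigma$ be a \emph{complex} measure of total mass one, within distance $\gep$ of a probability dominating $\nu_*$. Then (2) applies to $\mu=|\sigma|$, and the series
\begin{equation}\label{eq:series}
\varrho(\sigma,h):=\sum_{n\ge2}\int D_n(x+h)\,\sigma^{\otimes(n-1)}(\mathrm dx)
\end{equation}
converges and is bounded, uniformly in $\sigma$ and $h\ge h_*$. Its terms are polynomials in $\sigma$, so $\varrho$ is holomorphic along complex lines of measures.

Put $\bar m_n:=\int m_{0,n}(x+h)\,\sigma^{\otimes(n-1)}(\mathrm dx)$. The partial sums of \eqref{eq:series} are $\bar m_n-\bar m_{n-1}$, so
\begin{equation}\label{eq:cesaro}
\varrho(\sigma,h)=\lim_n\bar m_n/n\quad\text{uniformly in $\sigma$ and $h\geq h_*$}.
\end{equation}
In particular $\varrho(\sigma,h)=\partial_h\tf(\sigma,h)$ when $\sigma\in\cM$. This holomorphy is analogous to the analyticity of Lyapunov exponents in the probability weights, due to Peres \cite{P}.

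\subsection{Propagating regularity from one law to another}

We use two classical tools.
\begin{itemize}
\item[(T1)] \emph{Two-constants theorem} (see \cite[Ch.~4]{R}). Let $\Omega\subset\bbC$ be a bounded domain and $E,B\subset\Omega$ compact sets, with $E$ not polar. There is $\vartheta\in(0,1)$ such that $\sup_B|u|\le(\sup_E|u|)^\vartheta(\sup_\Omega|u|)^{1-\vartheta}$ for every bounded holomorphic $u$ on $\Omega$.
\item[(T2)] \emph{Chebyshev coefficients.} For a function $u$ on a compact interval $J$, let $a_j[u]$ be its coefficients in the Chebyshev polynomials of $J$, so that $|a_j[u]|\le2\sup_J|u|$. If $|u^{(r)}|\le A^{r+1}(r!)^s$ on $J$ for all $r$, then $|a_j[u]|\le C\exp(-cj^{1/s})$, with $C,c$ depending only on $A,s,J$. If $|a_j[u]|\le Ce^{-cj}$, then a continuous $u$ extends holomorphically to a neighborhood of $J$ that depends only on $c$ and $J$.
\end{itemize}
Applying (T1) to the Chebyshev coefficients of $\varrho(\sigma,\cdot)$ transports regularity in $h$ from a set of laws to the vicinity of a Dirac mass, where we can compute. This is the mechanism of the Bernstein--Siciak theorem on separately analytic functions \cite{S}.

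\section{Regularity in the localized phase: proof of Theorem~\ref{th:reg}}\label{sec:3}

For parts (1) and (2) fix $h_*>h_c(\nu)$ and apply Proposition~\ref{prop:key} with $\nu_*=\nu$. The estimates are uniform in $h\ge h_*$.

\begin{proof}[Proof of (1)]
Cauchy's inequality on a disc of radius $1/(8n)$ gives $|\partial_h^rD_n(x+h)|\le r!\,(8n)^r\,Cnq_n(x+h)$. So \eqref{eq:series} can be differentiated term by term, and
\[
|\partial_h^r\varrho(\nu,h)|\le C\,8^rr!\sum_nn^{r+1}e^{-cn}\le C^{r+1}(r!)^2.\qedhere
\]
\end{proof}

The same bound shows that each $\partial_h^r\varrho(\sigma,h)$ is continuous in $\sigma$ for the total variation norm.

\begin{proof}[Proof of (2)]
The law $\nu$ has a density $g$, and $\hat g''$ is bounded. Interpolating between $\hat g$ and $\hat g''$ on half-lines, we find $\kappa>0$ such that $|\hat g(t)|+|\hat g'(t)|\le C\exp(-4\kappa|t|^\theta)$.

Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Given a large integer $r$, write $g=g_0+g_1$ with $\hat g_0(t)=\hat g(t)\chi(t/r)$. The function $g_0$ is entire. For $|t|\le2r$ and $j\ge1$,
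\[
\max(1,|t|)^j\le(2r)^{(1-\theta)j}\,j!\,\kappa^{-j}e^{\kappa(1+|t|^\theta)}.
\]
Together with $\|u\|_{L^1}\le C(\|\hat u\|_{L^2}+\|\hat u'\|_{L^2})$, this yields
\[
\|g_1\|_{L^1}\le Ce^{-2\kappa r^\theta},\qquad \|g_0^{(j)}\|_{L^1}\le j!\,(Cr^{1-\theta})^j\quad(j\ge1).
\]
Set $w:=\iota\, r^{\theta-1}$ and $G:=\sum_{j\ge0}w^j|g_0^{(j)}|/j!$, so that $|g_0(y-z)|\le G(y)$ for $y\in\bbR$ and $|z|\le w$. If the constant $\iota>0$ is small and $r$ is large, the measure $\mu$ with density $G+e^{\kappa r^\theta}|g_1|$ satisfies $\|\mu-\nu\|\le\gep$.

For real $z$, the $n$-th term of $\varrho(\nu,h+z)$ equals $\sum_{A\subset\{1,\dots,n-1\}}I_A(z)$, where
\[
I_A(z):=\int D_n(x+h+z\ind_A)\prod_{j\in A}g_1(x_j)\prod_{j\notin A}g_0(x_j-z)\dd x.
\]
By Proposition~\ref{prop:key}(1), $I_A$ is holomorphic for $|z|<\min(w,1/(8|A|))$, and
\[
|I_A^{(r)}(0)|\le r!\,\max(1/w,8|A|)^r\,Cn\int q_n(x+h)\prod_{j\in A}|g_1(x_j)|\prod_{j\notin A}G(x_j)\dd x.
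\]
The inequality $y^r\le r^re^y$, with $y=\kappa r^\theta|A|$, gives $\max(1/w,8|A|)^r\le(Cr^{1-\theta})^re^{\kappa r^\theta|A|}$. Summing over $A$ and $n$ we obtain
\[
|\partial_h^r\varrho(\nu,h)|\le r!\,(Cr^{1-\theta})^r\sum_nCn\int q_n(x+h)\,\mu^{\otimes(n-1)}(\mathrm dx)\le C^{r+1}(r!)^{2-\theta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (3)]
By Lemma~\ref{lem:legendre} and a shift of the charges, it suffices to prove analyticity at $h=0$ when $x_j\ge a>0$ for all $j$. Let $c$ be as in Proposition~\ref{prop:key}(3). For $z\in\bbC$ set $\lambda_{i,j}(z):=\log(Z_{i,j}(x+z)/Z_{i,j}(x))$, with $\lambda_{i,j}(0)=0$. Let $d_{i,i+2}:=\lambda_{i,i+2}$ and $d_{i,j}:=\lambda_{i,j}-\lambda_{i+1,j}-\lambda_{i,j-1}+\lambda_{i+1,j-1}$ for $j-i\ge3$. Then
\begin{equation}\label{eq:telescope}
\lambda_{i,j}=\sum_{i\le k,\ l\le j,\ l-k\ge2}d_{k,l}.
\end{equation}
Put $e_n:=c/(16n_0)$ for $n\le n_0$ and $e_n:=C_1e^{-cn/2}$ for $n>n_0$. The constant $C_1$ is fixed below, independently of $n_0$, and $n_0$ is so large that $\sum_{n\geq2} e_n\le c/8$. We claim that on a disc $|z|<r_0\le c/8$ every $\lambda_{i,j}$ is holomorphic and $|d_{i,j}|\le e_{j-i}$.

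For $j-i\le n_0$ this holds if $r_0$ is small, because $|Z_{i,j}(x+z)/Z_{i,j}(x)-1|\le e^{n_0|z|}-1$. Let $n>n_0$ and assume the claim for $j-i<n$. By translation it suffices to treat $(i,j)=(0,n)$. By \eqref{eq:telescope},
\[
|(Z_{0,n-1}Z_{1,n})(x+z)|\ge e^{-cn/4}(Z_{0,n-1}Z_{1,n})(x).
\]
For $n_0$ large we have $q_n(x)\le1/2$, so \eqref{eq:switch} gives $(U_n+V_n)(x)\le2q_n(x)(Z_{0,n-1}Z_{1,n})(x)$. Also, passing from $x$ to $x+z$ multiplies the modulus of the weight of a pair by at most $e^{2n|z|}$. Using \eqref{eq:switch} again,
\[
\Big|\frac{Z_{0,n}Z_{1,n-1}}{Z_{0,n-1}Z_{1,n}}(x+z)-1\Big|\le2q_n(x)e^{2n|z|+cn/4}\le2Ce^{-cn/2}.
\]
Hence $Z_{0,n}(x+z)\ne0$, and $|d_{0,n}|\le C_1e^{-cn/2}$ with $C_1=8C$. This proves the claim.

The holomorphic functions $\lambda_{0,n}/n$ are thus bounded by $c/8$ on the disc. Almost surely they converge to $\tf(\nu,z)-\tf(\nu,0)$ for real $z$, and Vitali's theorem concludes.
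\end{proof}

\section{Griffiths singularities: proof of Theorem~\ref{th:griffiths}}\label{sec:4}

Let $a:=\min\operatorname{supp}\nu_1$. The set of non analyticity points is closed. By Lemma~\ref{lem:legendre} and Theorem~\ref{th:reg}(3), it is therefore enough to show that for each rational $h_0<-a$ the set
\[
\mathcal E(h_0):=\{p\in(0,1):\ \tf(\nu_p,h_0)>0\text{ and }\tf(\nu_p,\cdot)\text{ is analytic at }h_0\}
\]
is polar. Assume that it is not. In particular it is not empty, so $b+h_0>0$.

\subsection{From many values of $p$ to the expansion at $p=0$}

By (T2) and (P2), $\mathcal E(h_0)$ is covered by countably many compact sets of the form
\[
E=\big\{p\in[0,p_1]:\ |a_j[\varrho(\nu_p,\cdot)]|\le ke^{-j/k}\text{ for all }j\big\}.
\]
Here $k$ is an integer, the coefficients refer to an interval $J$ centered at $h_0$, and $\tf(\nu_{p_1},\min J)>0$. One of these sets is not polar.

Every $\nu_p$ with $p\in[0,p_1]$ dominates $\nu_{p_1}$. So $\varrho(\nu_p,h)$ is holomorphic in $p$ on a connected neighborhood of $[0,p_1]$, and bounded uniformly in $h\in J$. By (T1), $|a_j[\varrho(\nu_p,\cdot)]|\le Ce^{-\vartheta j/k}$ for $p$ in a disc around $0$. Write
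\[
\varrho(\nu_p,h)=\sum_{L\ge0}c_L(h)p^L.
\]
By Cauchy's inequality and (T2), \emph{all the $c_L$ extend holomorphically to the same open disc $\mathbb D$ centered at $h_0$}. We may shrink $\mathbb D$, and we will show that some $c_L$ has a pole in it.

\subsection{The coefficients $c_L$}

For real $h$ near $h_0$ consider the inter-arrival law $K_h(n):=K(n)e^{b+h-n\tf_0(b+h)}$, and let $u_h(n)$ be the probability that the corresponding renewal visits $n$. We have
\[
1+\sum_{n\ge1}u_h(n)e^{n\tf_0(b+h)}w^n=\Big(1-e^{b+h}\sum_{n\geq1}K(n)w^n\Big)^{-1}.
\]
For $h=h_0$ the only pole in $|w|\le e^{-\tf_0(b+h_0)}<1$ is a simple one at $w=e^{-\tf_0(b+h_0)}$, because $K(1)>0$. By Rouch\'e's theorem and the residue formula, for $\mathbb D$ small the functions $\tf_0(b+h)$, $u_h(n)$ and $u_h(\infty):=\lim_nu_h(n)$ extend holomorphically to $\mathbb D$, and uniformly on $\mathbb D$
\begin{equation}\label{eq:u}
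u_h(n)=u_h(\infty)+O(e^{-cn}),\qquad 1/C\le|u_h(n)|\le C.
\end{equation}

A \emph{pattern} is a finite set $T\subset\bbZ$ with labels $y_j\in\operatorname{supp}\nu_1$, $j\in T$. It encodes the environment equal to $y_j$ on $T$ and to $b$ elsewhere, and subsets inherit the labels. Set $\nu_1(T):=\prod_{j\in T}\nu_1(\{y_j\})$ and
\[
W_T(h):=\sum_{A\subset T}\pi_h(A)\prod_{j\in A}(e^{y_j-b}-1),
\]
where $\pi_h(\emptyset):=1$ and $\pi_h(\{t_1<\dots<t_k\}):=u_h(\infty)\prod_{i<k}u_h(t_{i+1}-t_i)$. For real $h$, $W_T(h)$ is the expectation of $\exp(\sum_{j\in T}(y_j-b)\ind_{j\in\tau})$ under the stationary $K_h$-renewal. In particular $W_T(h)\ge e^{-(b-a)|T|}$.

By \eqref{eq:u}, if $T_2$ lies to the right of $T_1$ at distance at least $d$, then on $\mathbb D$
\begin{equation}\label{eq:factor}
|W_T|\le C^{|T|},\qquad|W_{T_1\cup T_2}-W_{T_1}W_{T_2}|\le C^{|T_1|+|T_2|}e^{-cd}.
\end{equation}
By Cauchy's inequality, similar bounds hold for the derivatives on compact subsets of $\mathbb D$. For $|S|=L\ge1$ define
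\[
\Phi_S:=\sum_{T\subset S}(-1)^{|S\setminus T|}\,W_T'/W_T.
\]
Suppose that $|W_T|\ge\kappa>0$ on a compact set $B\subset\mathbb D$ for all $T\subset S$. If $L\geq2$, split $S=S_1\cup S_2$ at its largest gap $d\ge\operatorname{diam}(S)/L$. By \eqref{eq:factor}, $W_T'/W_T$ is, up to $O(e^{-cd})$, a function of $T\cap S_1$ plus a function of $T\cap S_2$. The alternating sum annihilates both. Therefore
\begin{equation}\label{eq:Phi}
\sup_B|\Phi_S|\le C(L,\kappa,B)\exp(-c\operatorname{diam}(S)/L).
\end{equation}

\begin{lemma}\label{lem:cL}
For $L\ge1$ and real $h\in\mathbb D$,
\begin{equation}\label{eq:cL}
c_L(h)=\sum_{S:\ |S|=L,\ \min S=0}\nu_1(S)\Phi_S(h).
\end{equation}
\end{lemma}

\begin{proof}
For $T\subset(0,n)$ let $W_T^{(n)}$ be the ratio between $Z_{0,n}(x+h)$ in the environment $T$ and in the environment $\emptyset$. It is given by the same formula as $W_T$, with the factor $u_h(\infty)$ in $\pi_h$ replaced by $u_h(t_1)u_h(n-t_k)/u_h(n)$. By \eqref{eq:u} it satisfies \eqref{eq:factor} uniformly in $n$, and it tends to $W_T$ uniformly on $\mathbb D$ as the distance of $T$ from $\{0,n\}$ grows. For real $h$ it is at least $e^{-(b-a)|T|}$, so the corresponding $\Phi_S^{(n)}$ satisfies \eqref{eq:Phi} at real points.

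Expanding $(\delta_b+p(\nu_1-\delta_b))^{\otimes(n-1)}$, we see that the coefficient of $p^L$ in $\bar m_n$ is $\sum\nu_1(S)\Phi_S^{(n)}$, summed over the patterns $S\subset(0,n)$ with $|S|=L$. Divide by $n$, and use \eqref{eq:cesaro} for complex $p$ together with dominated convergence.
\end{proof}

\subsection{Existence of a zero}

\begin{lemma}\label{lem:zero}
There is a pattern $T$ such that $W_T$ vanishes somewhere in $\mathbb D$.
\end{lemma}

\begin{proof}
We first find $t\in(0,1)$ such that $\mu_t:=(1-t)\delta_b+t\delta_a$ has critical point $h_0$. For $0<t<t'\le1$, a $\mu_t$-environment is obtained from a $\mu_{t'}$-environment by resetting each charge to $b$ independently with probability $1-t/t'$. Monotonicity, and Jensen's inequality applied to the resetting, give
\[
0\le h_c(\mu_{t'})-h_c(\mu_t)\le\log\big(1+(1-t/t')(e^{b-a}-1)\big).
\]
So $t\mapsto h_c(\mu_t)$ is continuous on $(0,1]$. Since $h_c(\mu_1)=-a>h_0$, and $h_c(\mu_t)\le-b+t(b-a)<h_0$ for small $t$, the required $t$ exists.

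Take a typical $\mu_t$-environment $x$, and let $T_n$ be the set of $j\in(0,n)$ with $x_j=a$, labeled by $a$. For real $h\in\mathbb D$, the law of $\tau\cap(0,n)$ under the stationary $K_h$-renewal is comparable, up to constant factors, with its law under the $K_h$-renewal pinned at $0$ and $n$. Indeed, $\sum_{d'\ge d}K_h(d')$ and $\sum_{d'\ge d}(d'-d+1)K_h(d')$ are both comparable with $K_h(d)$, and \eqref{eq:u} holds. So $W_{T_n}(h)$ is comparable with $W_{T_n}^{(n)}(h)$, and
\[
\lim_n\frac1n\log W_{T_n}(h)=\tf(\mu_t,h)-\tf_0(b+h).
\]
Suppose that no $W_{T_n}$ vanishes in $\mathbb D$. Then the functions $n^{-1}\log W_{T_n}$ are holomorphic, and by \eqref{eq:factor} their real parts are uniformly bounded above. By the Borel--Carath\'eodory inequality and Vitali's theorem, the limit is analytic at $h_0$. This is impossible, since $\tf(\mu_t,\cdot)$ vanishes to the left of $h_0$ and is positive to the right.
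\end{proof}

\subsection{The first poles cannot cancel}

Let $L\geq 1$ be the smallest cardinality of a pattern $T$ for which $W_T$ has a zero in $\mathbb D$. Fix a compact set $B\subset\mathbb D$.

We have $\inf_{|T|<L}\inf_B|W_T|>0$, by induction on $|T|$. Indeed, patterns of large diameter are handled by \eqref{eq:factor}, and up to translation there are finitely many others, none with a zero in $B$. The same argument bounds $|W_S|$ from below on $B$ for all $S$ with $|S|=L$ and sufficiently large diameter. By \eqref{eq:Phi}, all but finitely many terms of \eqref{eq:cL} are holomorphic near $B$, and their sum converges uniformly on $B$.

The right-hand side of \eqref{eq:cL} is thus meromorphic in $\mathbb D$. Its poles come only from the terms $\nu_1(S)W_S'/W_S$ with $|S|=L$. All these terms have \emph{positive} residues, and at least one of them has a pole. So the right-hand side has a pole in $\mathbb D$, while it coincides on the real diameter with the holomorphic function $c_L$. This contradiction proves Theorem~\ref{th:griffiths}. \qed

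\section{Optimality of the Gevrey index: proof of Theorem~\ref{th:optimal}}\label{sec:5}

Set $\gamma:=\min(\alpha,1)$. Given a compact interval $J$, a number $s\in(1,1+\gamma)$ and $A>0$, let $\mathcal A$ be the set of $\nu\in\cM$ such that $\tf(\nu,\min J)>0$ and
\begin{equation}\label{eq:hyp}
\sup_{h\in J}|\partial_h^r\varrho(\nu,h)|\le A^{r+1}(r!)^s\quad\text{for all }r.
\end{equation}
Countably many choices of $(J,s,A)$ suffice, and the Dirac masses form a nowhere dense set. By Baire's theorem and Lemma~\ref{lem:legendre}, it is enough to show that $\mathcal A$ is nowhere dense.

Suppose it is not. Since $\partial_h^r\varrho$ is continuous in $\nu$, \eqref{eq:hyp} then holds on a neighborhood of some $\nu_0\in\mathcal A$. After translating the charges, we may assume that $J$ is centered at $0$. We will reach a contradiction by testing on
\[
\nu_{p,b}:=(1-p)\delta_b+p\delta_0,
\]
with $b$ large. These laws approximate the reduced model of \cite{KM,GG}. Let $c_{L,b}(h)$ be the coefficient of $p^L$ in $(1-p)^{-2}\varrho(\nu_{p,b},h)$. Below, constants do not depend on $b$, $L$, $r$ or $N$.

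\subsection{An upper bound on the derivatives of $c_{L,b}$}

By (P2), if $b_0\geq1$ is large then the law $\nu_*$ of $\min(x,b_0)$ under $\nu_0$ satisfies $\tf(\nu_*,\min J)>0$. For $t\in[0,1]$ and $b\ge b_0$, the law $(1-t)\nu_0+t\delta_b$ dominates $\nu_*$. Hence there are a neighborhood $\Omega$ of $[0,1]$ and $p_0\in(0,1/2)$, independent of $b$, such that
\[
a_j(t,p):=a_j\big[\varrho((1-t)\nu_0+t\nu_{p,b},\cdot)\big]
\]
is holomorphic and bounded by $C$ for $t\in\Omega$ and $|p|<2p_0$.

Increasing $b_0$ if necessary, there is $k$ such that the law $(1-t)\nu_0+t\nu_{p,b}$ satisfies \eqref{eq:hyp} for $t\in[0,e^{-kb}]$ and $p\in[0,p_0]$. For such $t$ and $p$, (T2) gives $|a_j(t,p)|\le C\exp(-cj^{1/s})$. We propagate this bound in three steps.
\begin{itemize}
\item By (T1), rescaled by the factor $e^{-kb}$, it holds with a smaller $c$ on the disc $|t|\le e^{-kb}$.
\item By Hadamard's three circles theorem, it holds on a fixed disc in $t$, with $c$ replaced by a constant multiple of $1/b$.
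\item By (T1) in $t$, and then in $p$, we get $|a_j(1,p)|\le C\exp(-cj^{1/s}/b)$ for complex $|p|\le p_0$.
\end{itemize}
Therefore $|a_j[c_{L,b}]|\le C^{L+1}\exp(-cj^{1/s}/b)$. The $r$-th derivative of the $j$-th Chebyshev polynomial at the center of $J$ is at most $(Cj)^r$ in modulus. Summing over $j$ gives, for $r\ge1$,
\begin{equation}\label{eq:upper}
\frac{|c_{L,b}^{(r)}(0)|}{r!}\le C^{L+r}\,b^{6r}\,r^{(s-1)r}.
\end{equation}

\subsection{Zeros of the homogeneous partition function}

Let $\cZ_\ell(h)$ be $Z_{0,\ell+1}$ with all its $\ell$ charges equal to $h$, and let $\phi_\ell:=\cZ_\ell/\cZ_\ell(0)$. Fix a large integer $N$. Let $R$ be the smallest modulus of a zero of one of $\cZ_1,\dots,\cZ_N$, and let $L\le N$ be an index for which it is attained. Put
\[
\Lambda:=NR^{1/\gamma}+\log N.
\]
For $h\le0$ we have $K(\ell+1)\le\cZ_\ell(h)\le\cZ_\ell(0)\le1$, and for $h\ge0$ we have $\cZ_\ell(h)\le e^{(\ell+1)\tf_0(h)}$. By (P1), for $0\leq\ell\le N$,
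\begin{equation}\label{eq:growth}
|\phi_\ell(h)|\le\phi_\ell(|h|)\le e^{C\Lambda}\qquad(|h|\le8R).
\end{equation}

\begin{lemma}\label{lem:R}
We have $R\le N^{-\gamma}(\log N)^C$, and hence $\Lambda\le(\log N)^C$.
\end{lemma}

\begin{proof}
The function $g:=\log\phi_N$ is holomorphic for $|h|<R$. By \eqref{eq:growth} and the Borel--Carath\'eodory inequality, $|g|\le C\Lambda$ for $|h|\le R/2$. Moreover $|g|\le C\log N$ on $[-R/2,0]$. The harmonic measure of a radial slit of a disc tends to one as the tip is approached. So there is $\iota>0$, depending only on $\gamma$, such that
\[
g(\iota R)\le C\Lambda^{\gamma/2}\log N.
\]
For a lower bound let $m:=\lfloor N^\gamma/(\log N)^2\rfloor$. Since $\bE[\min(\tau_1,N)]\le CN^{1-\gamma}\log N$, Markov's inequality gives $\bP(\tau_m\le N)\ge1/2$. Keeping only the paths with exactly $m$ interior points, we get $g(\iota R)\ge\iota Rm-C\log N$.

With $y:=RN^\gamma$, the two bounds give $y\le C(\log N)^3(y^{1/2}+\log N)$. Hence $y\le C(\log N)^6$.
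\end{proof}

For $\ell\le N$ let $\zeta_1,\dots,\zeta_n$ be the zeros of $\phi_\ell$ in $|h|\le4R$, with multiplicity. By Jensen's formula and \eqref{eq:growth}, $n\le C\Lambda$. Write
\[
\phi_\ell(h)=e^{\psi(h)}\prod_{i=1}^n(1-h/\zeta_i),\qquad\psi(0)=0,
\]
for $|h|<4R$. On $|h|=8R$ the product has modulus at least one. The maximum principle and the Borel--Carath\'eodory inequality therefore give $|\psi|\le C\Lambda$ for $|h|\le2R$. We draw two consequences.

First, since $|\zeta_i|\ge R$,
\begin{equation}\label{eq:lowerphi}
|\phi_\ell(h)|\ge e^{-C\Lambda\log N}\quad\text{on }B:=\{|h|\le(1-N^{-2})R\}.
\end{equation}

Second, take $\ell=L$. The numbers $w_i:=(R/\zeta_i)^N$ have maximal modulus one. We recall Tur\'an's observation that $|\sum_iw_i^k|\ge1/n$ for some $k\in\{1,\dots,n\}$. Otherwise, by Newton's identities, the $n$ elementary symmetric functions of the $w_i$ would all be smaller than $1/n$ in modulus, and $\prod_i(w-w_i)$ could not have a root of modulus one.

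Set $r:=kN\in[N,C\Lambda N]$. The coefficient of $h^{r-1}$ in $\cZ_L'/\cZ_L$ is $-\sum_i\zeta_i^{-r}+O(r\Lambda(2R)^{-r})$. For $N$ large, therefore,
\begin{equation}\label{eq:turan}
\frac{|(\cZ_L'/\cZ_L)^{(r-1)}(0)|}{(r-1)!}\ge\frac{R^{-r}}{2n}.
\end{equation}

\subsection{Comparison with the reduced model}

We now choose $b:=\Lambda^3$.

\begin{lemma}\label{lem:cluster}
For $N$ large and real $h\in B$, we have $c_{L,b}=1+\cZ_L'/\cZ_L+Y'$, where $Y$ is holomorphic on $B$ and $|Y|\le e^{-b/4}$.
\end{lemma}

\begin{proof}
Consider an environment on $(0,n')$ with values in $\{0,b\}$ and at most $L$ charges equal to $0$. Call a site \emph{strong} if its charge is $b$ or if it is one of the endpoints $0,n'$. Consecutive strong sites delimit \emph{blocks} of $\ell_i\ge0$ sites of charge $0$.

A \emph{polymer} is a nonempty set $I$ of interior strong sites that are consecutive among the strong sites. Decomposing a path according to the maximal polymers that it avoids gives
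\begin{equation}\label{eq:polymer}
Z_{0,n'}(x+h)=e^{(b+h)M}\prod_i\cZ_{\ell_i}(h)\;\Xi,\qquad\Xi:=\sum_{\mathcal I}\prod_{I\in\mathcal I}w_I.
\end{equation}
Here $M$ is the number of interior strong sites, and $\mathcal I$ ranges over the families of disjoint, non adjacent polymers. The activity is
\[
w_I:=e^{-(b+h)|I|}\,Z^I(h)\Big/\prod\cZ_{\ell_i}(h).
\]
The product is over the $|I|+1$ blocks adjacent to the sites of $I$, and $Z^I(h)$ is the total weight of the paths that avoid $I$ and join the two strong sites surrounding it.

Insert the sites of $I$ into such a path from left to right, without their charges. Each new point is within distance $N+1$ of the previous one, so by \eqref{eq:K}
\[
|Z^I(h)|\le Z^I(|h|)\le(CN^{1+\alpha})^{|I|}\prod\cZ_{\ell_i}(|h|).
\]
Together with \eqref{eq:growth} and \eqref{eq:lowerphi}, this gives $|w_I|\le e^{-b|I|/2}$ on $B$ for $N$ large.

We apply the cluster expansion \cite{KP}. For interval polymers with $|w_I|\le\epsilon^{|I|}$ and $\epsilon$ small, it gives $\log\Xi=\sum_IY_I$. Here $Y_I$ is the sum over the clusters whose union is $I$. It is holomorphic in the activities of the polymers contained in $I$, and $|Y_I|\le(C\epsilon)^{|I|}$. In our case, for $|I|=k$, $Y_I$ is a function $Y_{\ell_0,\dots,\ell_k}(h)$ of the lengths of the adjacent blocks. It is holomorphic on $B$ and bounded by $e^{-bk/3}$.

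The terms of order at most $L$ in $p$ of $\bar m_{n'}$ involve only environments with at most $L$ charges equal to $0$. We may thus compute them from the logarithmic derivative of \eqref{eq:polymer}. At a given position in the bulk, $k+1$ successive blocks of lengths $\ell_0,\dots,\ell_k$ occur with probability $(1-p)^{k+2}p^{\ell_0+\dots+\ell_k}$. Dividing by $n'$ and using \eqref{eq:cesaro}, we obtain, modulo $p^{L+1}$,
\[
\frac{\varrho(\nu_{p,b},h)}{(1-p)^2}=\frac1{1-p}+\sum_{\ell\le L}p^\ell\frac{\cZ_\ell'}{\cZ_\ell}+\sum_{k\ge1}(1-p)^k\sum_{\ell_0+\dots+\ell_k\le L}p^{\ell_0+\dots+\ell_k}\,Y'_{\ell_0,\dots,\ell_k}.
\]
The passage to the limit, and the bound on $Y$, both follow from
\[
\sum_{k\ge1}2^{k+2}(L+1)^{k+1}e^{-bk/3}\le e^{-b/4},
\]
which holds for $N$ large because $b\ge(\log N)^3$.
\end{proof}

Since $r\le N^2$, Cauchy's inequality bounds the coefficient of $h^{r-1}$ in $Y'$ by $Cre^{-b/4}R^{-r}\le R^{-r}/(4n)$. Combining this with \eqref{eq:turan}, \eqref{eq:upper} and $L\le r$, we find
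\[
\frac{R^{-r}}{4n}\le\big(Cb^6r^{s-1}\big)^r.
\]
Take $r$-th roots and use Lemma~\ref{lem:R}. We get $N^\gamma\le N^{s-1}(\log N)^C$ for all large $N$, which is false because $s<1+\gamma$. This proves Theorem~\ref{th:optimal}. \qed

\section{On the meeting of two replicas: proof of Proposition~\ref{prop:key}}\label{sec:6}

\begin{proof}[Proof of (1)]
If $\sum_j|z_j|\le1/4$, then $|Z_{i,j}(x+z)/Z_{i,j}(x)-1|\le e^{1/4}-1<1/3$. This settles $n=2$. For $n\ge3$ it shows that
\[
\Delta(z):=\log\frac{Z_{0,n}Z_{1,n-1}}{Z_{0,n-1}Z_{1,n}}(x+z)
\]
is holomorphic, with $|\Delta(z)-\Delta(0)|\le C$. By \eqref{eq:switch},
\[
e^{\Delta(z)}=\frac{1-V_n/(Z_{0,n-1}Z_{1,n})}{1-U_n/(Z_{0,n}Z_{1,n-1})}(x+z),
\]
and the two inner ratios are at most $Cq_n(x)$ in modulus. So $|\Delta(z)|\le Cq_n(x)$ when $q_n(x)$ is small, and $|\Delta(z)-\Delta(0)|\le Cq_n(x)$ in all cases. Since $D_n(x+z)$ is the derivative of $\Delta$ in the direction $(1,\dots,1)$, Cauchy's inequality with radius $1/(8n)$ concludes.
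\end{proof}

\begin{proof}[Proof of (2) and (3)]
We may take $h_*=0$. Let $\kappa:=\tf(\nu_*,0)/2$. Place $m:=\lfloor(n-3)/R\rfloor$ disjoint blocks of $R$ consecutive sites in $\{2,\dots,n-2\}$. It suffices to treat large $n$, so we assume $n\le2mR$. Call a block $\{l,\dots,r\}$ \emph{good} if
\[
\min_{l\le j\le r}x_j\ge-M\quad\text{and}\quad e^{x_l+x_r}Z_{l,r}(x)\ge e^{\kappa R}.
\]
This is an increasing event. We choose $R$, and then $M$, so large that a block is bad with $\nu_*$-probability at most $\frac12(2e)^{-8}$, and that
\begin{equation}\label{eq:Rlarge}
e^{\kappa R/8}\big(c_0R^{-1-\alpha}e^{-1-\alpha}\big)^2\ge2e.
\end{equation}
Assume for now that at most $m/8$ blocks are bad. In Steps 1 and 2, probabilities refer to the four path measures appearing in $q_n$.

\emph{Step 1: each path visits most blocks.} If a path misses at least $m/4$ blocks, it misses a set $\mathcal B$ of at least $m/8$ good blocks. Fix $\mathcal B$, and add to the path, in each block of $\mathcal B$, an arbitrary path joining the two ends of that block. This operation is injective.

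Outside the blocks of $\mathcal B$ it creates at most $2m$ new gaps, of total length at most $n$. We have $K(d)\ge c_0R^{-1-\alpha}e^{-(1+\alpha)d/R}$, and the gaps that are removed have weight at most one. After summing over the added paths, the weight is thus multiplied by at least
\[
e^{\kappa Rm/8}\big(c_0R^{-1-\alpha}e^{-1-\alpha}\big)^{2m}\ge(2e)^m.
\]
There are at most $2^m$ choices of $\mathcal B$. So a path misses $m/4$ blocks or more with probability at most $e^{-m}$.

\emph{Step 2: two such paths meet.} If both paths of a pair miss fewer than $m/4$ blocks, at least $3m/8$ good blocks are visited by both. Fix the second path $\tau'$, and consider the first paths $\tau$ that have this property but do not meet $\tau'$. Let $X(\tau)$ consist of the first point of $\tau'$ in each good block visited by both.

By \eqref{eq:K}, adding a set $X\subset X(\tau)$ to $\tau$ multiplies the weight by at least $c_1^{|X|}$, with $c_1:=c_0e^{-M}R^{-1-\alpha}$. The map $(\tau,X)\mapsto\tau\cup X$ is injective, because $X$ is the set of points where $\tau\cup X$ meets $\tau'$. The probability of these paths $\tau$ is therefore at most $(1+c_1)^{-3m/8}$.

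We have proved that
\begin{equation}\label{eq:qn}
q_n(x)\le4e^{-m}+2(1+c_1)^{-3m/8}+2\cdot\ind_{\{\text{more than $m/8$ blocks are bad}\}}.
\end{equation}
For (3), take $\nu_*=\delta_a$. All blocks are then good, and the claim follows.

\emph{Step 3: integration.} Let $\|\mu-\nu\|\le\gep$, with $\nu$ a probability dominating $\nu_*$, and let $h\ge0$. We have $\|\mu^{\otimes R}-\nu^{\otimes R}\|\le(1+\gep)^R-1$. By monotonicity, for $\gep$ small the event that a block is bad for $x+h$ has $\mu^{\otimes R}$-measure at most $(2e)^{-8}$. The event in \eqref{eq:qn} then has $\mu^{\otimes(n-1)}$-measure at most $2^m(2e)^{-m}(1+\gep)^n$. Hence
\[
\int q_n(x+h)\,\mu^{\otimes(n-1)}(\mathrm dx)\le(1+\gep)^n\big(6e^{-m}+2(1+c_1)^{-3m/8}\big).
\]
Since $m\ge n/(2R)$, this decays exponentially in $n$ once $\gep$ is small enough.
\end{proof}

\end{document}
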